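# Pseudoholomorphic cylinders and symplectic tori in symplectic Calabi–Yau surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed symplectic four-manifold with torsion first Chern class and positive first Betti number contains an incompressible embedded symplectic torus. The torus can be chosen so that a prescribed nonzero class in $H^1$ is nonzero on it. This applies to an arbitrary symplectic form on $T^4$, where the Gromov–Taubes invariants give no curves. We first construct a compact family of disjoint pseudoholomorphic cylinders in an infinite cyclic cover, and then prove a closing lemma for it.

## 1 Introduction and main results

By a *symplectic Calabi–Yau surface* we mean a closed connected symplectic four-manifold with torsion first Chern class. Donaldson [D2] and Li [L1] conjectured that it is diffeomorphic to a K3 surface, an Enriques surface or a torus bundle over the torus. Morgan–Szabó [MSz], Bauer [Ba] and Li [L2] confirmed this at the level of homology, and Friedl–Vidussi [FV] determined the homeomorphism type for the known fundamental groups. All the conjectural models are fibred by tori. As an approach to the conjecture, Li [L3, §4.2.1] posed the problem of detecting symplectic tori.

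The usual constructions settle only part of this problem. Donaldson's surfaces [D1] have positive square, so they are not tori. When $b^+=1$, wall crossing and Taubes' theorem [T, LL1, LL2] give a torus if $b_1=0$ or if the cup product on $H^1$ is nonzero. When $b^+>1$, the Gromov–Taubes invariant of every nonzero class vanishes, and a generic complex torus has no closed curves at all.

Li observes that a homology K3 surface carrying a winding family of symplectic forms contains a torus that is symplectic for some form in the family. He also mentions, in one sentence without proof or reference, that a torus can be found in homology torus bundles. We know of no proof in the literature when $b^+>1$, even on the standard smooth $T^4$. Our main result is the following stronger statement.

**Theorem 1.1.** *Let $(X,\omega)$ be a symplectic Calabi–Yau surface and $0\ne\theta\in H^1(X;\mathbb Z)$. Then there is an embedded $\omega$-symplectic torus $T\subset X$ such that*

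(i) *$T\cdot T=0$;*

(ii) *$\theta|_T\neq0$;*

(iii) *$\pi_1(T)\to\pi_1(X)$ is injective.*

Together with the homological classification and the known case $b^+=1$, $b_1=0$, this gives:

**Corollary 1.2.** *A symplectic Calabi–Yau surface with no embedded symplectic torus has the homology of the K3 surface.*

The homology K3 case remains open, since our method needs an infinite cyclic cover.

We may take $\theta$ primitive. Let $\hat X\to X$ be the corresponding cover and $\tau$ its deck generator. Fix a smooth function $s:\hat X\to\mathbb R$ with $s\circ\tau=s+1$, and a compatible almost complex structure $J$ on $X$. A *cylinder* will mean a properly embedded $J$-holomorphic open annulus in $\hat X$ on whose two ends $s$ tends to $-\infty$ and $+\infty$.

**Theorem 1.3.** *Suppose also that $[\omega]$ is rational. For every compatible $J$ there is a nonempty $\tau$-invariant family $\mathcal Z$ of pairwise disjoint cylinders which is compact in the $C^\infty_{\rm loc}$ topology. Their core circles are nonzero in $H_1(\hat X;\mathbb R)$.*

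Thus $X$ contains a compact lamination by $J$-holomorphic cylinders and tori. For comparison, Bangert [Ban] found entire curves in almost complex tori tamed by a *linear* symplectic form.

The proof starts from the fact that the intersection form of $\hat X$ vanishes. A long piece of $\hat X$ therefore lies in a manifold with boundary and $b^+=1$, where wall crossing provides monopoles. We let the length tend to infinity before Taubes' parameter, so the ends contribute nothing on average. The limiting curves have exactly the area per period that forces zero self-intersection.

Besides [KM, T, PPS, RT], we use integral estimates of the kind presented in [Ko], Mather's idea of minimizing measures [Ma], and the selection of a closest return from Pugh's closing lemma [Pu]. Long holomorphic curves with little topology per unit length are used for a different purpose in [CP].

Section 2 contains preliminaries. Section 3 constructs long curves with a sharp area bound. Theorem 1.3 is proved in Section 4, and Theorem 1.1 in Section 5.

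## 2 The infinite cyclic cover

The tangent planes of our torus will be arbitrarily close to $J$-complex lines. We may therefore replace $\omega$ by a nearby rational form, taking $J$ compatible with the new form and tamed by the old one. From now on $[\omega]$ is rational and the metric is $\omega(\cdot,J\cdot)$. Homology has real coefficients, and cycles are identified with their Poincaré duals.

### 2.1 Topology

We arrange that $0$ is a regular value of $s$ and that $Y=s^{-1}(0)$ is connected. Put $\hat X_I=s^{-1}(I)$ and $X_n=\hat X/\tau^n$.

**Lemma 2.1.** (i) *$H_*(\hat X)$ is finite dimensional, and the intersection form on $H_2(\hat X)$ vanishes.*

(ii) *A class in $H^2(X_n)$ which vanishes outside a collar of a regular level of $s$ is dual to a cycle in that level, and has square zero. In particular this holds if its pullback to $\hat X$ vanishes.*

(iii) *The map $\cap[Y]:H^2(\hat X)\to H_1(\hat X)$ is an isomorphism, and $[\omega]\cap[Y]\ne0$.*

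*Proof.* The Betti numbers of the $X_n$ are bounded by [Ba, L2], and $H_*(\hat X)/(\tau^n-1)$ injects into $H_*(X_n)$. Hence the finitely generated $\mathbb R[\tau^{\pm1}]$-module $H_*(\hat X)$ is torsion, and so finite dimensional. A finite set of cycles spanning $H_2(\hat X)$ is disjoint from a distant translate, which also spans. This proves (i).

Part (ii) follows from the exact sequence of the collar, since a cycle in a level can be pushed off that level. The isomorphism in (iii) is Milnor duality [Mi]. Finally, $[\omega]\neq0$ on $\hat X$ by (ii). $\Box$

By (iii) there is a closed oriented surface $P\subset Y$ with $\omega(P)>0$. By (i) its class in $H^2(X)$ pulls back to zero on $\hat X$. For sufficiently divisible $k>0$ choose a Hermitian line bundle $E\to X$ with
$$c_1(E)=k\Big([\omega]-\frac{[\omega]^2}{2\omega(P)}[P]\Big).$$
Then
$$c_1(E)^2=0,\qquad c_1(E)|_{\hat X}=k[\omega],\qquad c_1(E)\cdot[\omega]=a:=\tfrac k2[\omega]^2.\tag{2.1}$$

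### 2.2 Holomorphic cycles

A *$J$-cycle* is a locally finite sum of irreducible proper $J$-holomorphic curves with positive integer multiplicities. Convergence of $J$-cycles means weak convergence of currents. We use the following facts.

* A locally integral cycle calibrated by $\omega$ is a $J$-cycle [RT]. Hence, by the Federer–Fleming theorem, $J$-cycles with locally bounded area subconverge to a $J$-cycle.
* A curve has a definite amount of area near each of its points [Sik]. Convergence with multiplicity one to a smooth curve is smooth, by Allard's theorem.
* Intersections of distinct irreducible curves are positive. If $c_1$ is torsion, a closed irreducible curve of geometric genus $g$ has square $2(g+\delta)-2$. Here $\delta\geq0$, with equality exactly for embedded curves [MS].

**Lemma 2.2.** *Let cylinders $Z_\nu$ converge smoothly to a cylinder $Z$. Let $R\subset Z$ be a compact essential annulus whose interior contains $Z\cap s^{-1}(\sigma)$. For large $\nu$ the nearby annulus $R_\nu\subset Z_\nu$ is essential, and its two complementary components lie in $\{s<\sigma\}$ and $\{s>\sigma\}$.*

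*Proof.* The annulus $R_\nu$ contains $Z_\nu\cap s^{-1}(\sigma)$, and its boundary circles lie on opposite sides of this level. So do the two complementary components. Both are noncompact, since $s$ is unbounded above and below on $Z_\nu$. $\Box$

## 3 Long curves with a sharp area bound

In this section we prove the following.

**Proposition 3.1.** *For a suitable $k$ and every positive integer $L$, there is a $J$-cycle in $\hat X_{(0,L)}$ which is dual to $k[\omega]$ and has area at most $aL$.*

### 3.1 Wall crossing on a manifold with boundary

We use the conventions of [KM]. Let $U$ be a compact connected oriented four-manifold with connected boundary $M$. Let $\mathfrak s$ be a spin$^c$ structure which is torsion on $M$, and let $A_*$ be a spin$^c$ connection with $A_*^t$ flat near $M$. Let $\Omega$ be a closed two-form and $\eta=d\lambda$, where $\Omega$ and $\lambda$ vanish near $M$. Set
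$$\varpi=\tfrac12(iF_{A^t}-\eta),\qquad \Xi=\varpi-t\Omega,$$
and write $\varpi_*,\Xi_*$ when $A=A_*$. Thus $[\varpi_*]=\pi c_1(\mathfrak s)$. On $U\cup([0,\infty)\times M)$ consider
$$D_A^+\Phi=0,\qquad \rho(-i\,\Xi^+)=(\Phi\Phi^*)_0.\tag{3.1}$$

These equations are perturbed on the collar and the end as in [KM, §24]. On $M$ we fix an admissible perturbation which is the gradient of a bounded function. As in [KM, §35.1], its restriction to the reducibles comes from a Morse–Smale function on the torus $\mathbb T$ of flat connections. The additional perturbation on the collar is generic and small. All solutions are required to converge to a critical point.

**Lemma 3.2.** *There is a constant $c_M$, depending only on the data on $M$, with the following property. Suppose that $b^+(U)=1$ and $c_1(\mathfrak s)^2-{\rm sign}(U)>c_M$. Suppose that the classes $[\Xi_*]$ for $t=0$ and $t=t_1$ have positive squares and negative product. Then (3.1) has a solution for $t=0$ or for $t=t_1$.*

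*Proof.* Work over $\mathbb F_2$, in the blown-up configuration space, and divide only by null-homotopic gauge transformations. The critical points on $M$ are then those of the cover with group $H^1(M;\mathbb Z)$. Prescribe generic values for the integrals of $A^t-A_*^t$ over interior loops forming a basis of $H_1(U;\mathbb Z)/{\rm torsion}$. Let $\mathcal M(\mathfrak b)$ be the resulting space of solutions with limit $\mathfrak b$, where $t$ ranges over $[0,t_1]$.

Consider first the reducibles. For these the perturbation only makes the harmonic part of the connection follow a gradient line on $\mathbb T$. They exist exactly when $\Xi_*$ is orthogonal to the line of $L^2$ self-dual harmonic forms. By the light cone lemma this happens for one value of $t$, and transversally. The loop conditions select one connection, which generically converges to a local minimum on $\mathbb T$.

The blown-up solutions over this connection are described by projectivized kernels of weighted Dirac operators. As in the proof of [KM, Proposition 39.1.2], their zero-dimensional part is a single point. Its limit $\mathfrak b_0$ lies over that minimum. By the index theorem, the grading $j$ of $\mathfrak b_0$ differs from $\frac14(c_1(\mathfrak s)^2-{\rm sign}(U))$ by an amount bounded in terms of $M$.

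The generator $\mathfrak b_0$ is not a boundary in the reducible complex. Indeed, filter this complex by Morse index [KM, §§33.3, 35.1]. The $E^2$ term is the homology of the universal cover of $\mathbb T$, tensored with a Laurent polynomial ring. It is concentrated in Morse index zero, and $\mathfrak b_0$ is nonzero in it.

Choose $c_M$ so that all critical points of grading at least $j-1$ are boundary-stable. For $\mathfrak b$ of grading $j$, the space $\mathcal M(\mathfrak b)$ is one-dimensional. By [KM, §§24.6–24.7], its compactification has three kinds of boundary points:

* solutions with $t\in\{0,t_1\}$;
* reducible solutions;
* solutions broken at a boundary-stable critical point of grading $j+1$.

In the last case the trajectory on the cylinder is reducible. If the first kind were absent, counting boundary points would show that $\mathfrak b_0$ is a boundary. $\Box$

### 3.2 The manifolds $U_N$

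Let $\gamma\subset Y$ be a knot dual to $c_1(E)|_Y$. It is nonzero in $H_1(\hat X)$ by Lemma 2.1(iii). Attach two 2-handles to $\hat X_{[-1,N+1]}$, along $\tau^{-1}\gamma$ and $\tau^{N+1}\gamma$. Join the two boundary components by a 1-handle. Call the result $U_N$.

The part of $U_N$ outside $\hat X_{[0,N]}$ is independent of $N$, and so is $M=\partial U_N$. All data on this part will be chosen independently of $N$. The image of $H_2(\hat X_{[-1,N+1]})$ in $H_2(U_N)$ is isotropic. It has codimension at most one because $\gamma\ne0$. Hence $b^\pm(U_N)\le1$.

Since $\gamma$ is not torsion in $H_1(Y;\mathbb Z)$, the space $H_2(M)$ is spanned by surfaces in the two copies of $Y\setminus\gamma$. Both $\omega$ and $c_1(E)$ vanish on these. So $\omega|_{\hat X_{[0,N]}}$ extends to a closed form $\Omega$ vanishing near $M$. Likewise $\mathfrak s_\omega\otimes E$ extends to a spin$^c$ structure which is torsion on $M$.

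Twist this structure by $m$ times a copy of $P$ in $\hat X_{(-1,0)}$, and call the result $\mathfrak s$. The twist increases $c_1^2$ by $8mk\,\omega(P)$. Let $A_0$ be Taubes' connection on $K^{-1}$. The form $iF_{A_0}$ is exact on $X$, and we define $\eta$ by cutting off a periodic primitive outside $\hat X_{[0,N]}$. Choose $A_*$ periodic on $\hat X_{[0,N]}$.

By (2.1), $c_1(\mathfrak s)^2$ is independent of $N$, and
$$\int\varpi_*\wedge\Omega=2\pi aN+O(1),\qquad \int\Omega\wedge\Omega=[\omega]^2N+O(1).\tag{3.2}$$
Fix $m$ large. For each $r>8\pi k$, Lemma 3.2 then applies with $t_1=r/4$ and all large $N$.

### 3.3 Average energy estimates

Let $(A,\Phi)$ be a solution on $U_N$. Let $\zeta:U_N\to[0,1]$ be Lipschitz and equal to $1$ outside $\hat X_{[0,N]}$. We claim that
$$\int\zeta\big(|\Xi|^2+|\nabla_A\Phi|^2+\tfrac18|\Phi|^4\big)\le\int(1-\zeta)\,\Xi\wedge\Xi-\int\Xi_*\wedge\Xi_*+C_t\int\big(\zeta+|d\zeta||\Phi||\nabla_A\Phi|\big),\tag{3.3}$$
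with $C_t$ independent of $N$.

This is the computation of [KM, §4.5 and Lemma 24.5.1] with a weight. By the Weitzenböck formula, the $\zeta$-weighted square norm of the unperturbed equations is
$$\int\zeta\big(|\Xi|^2+|\nabla_A\Phi|^2+\tfrac14|\Phi|^4\big)+\int\Xi_*\wedge\Xi_*+2\mathcal L-\int(1-\zeta)\,\Xi\wedge\Xi,$$
up to an error bounded by $C_t\int(\zeta|\Phi|^2+|d\zeta||\Phi||\nabla_A\Phi|)$. Here $\mathcal L$ is the Chern–Simons–Dirac functional of the restriction to $M$. It is bounded below, because the perturbed functional decreases along the end to one of finitely many critical values. The square norm itself equals that of the perturbation, which is at most $C(1+\int\zeta|\Phi|^2)$. Absorbing the quadratic terms into the quartic one gives (3.3).

Taking $\zeta=1$ bounds the left side of (3.3) by $C_tN$. Now let $\chi$ be a cutoff supported in $\hat X_{[0,N]}$, equal to $1$ on $\hat X_{[\sqrt N,N-\sqrt N]}$, with $|d\chi|\le CN^{-1/2}$. For a function or four-form $h$ write
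$$\langle h\rangle=\frac1N\int\chi h.$$
*Relations between these averages are understood up to errors tending to zero as $N\to\infty$ with $t$ fixed.* The bound just obtained allows integration by parts in them.

Put $f=*(\varpi\wedge\omega)$. Then
$$\langle f\rangle=2\pi a,\qquad \langle\varpi\wedge\varpi\rangle\ge0.\tag{3.4}$$
The first relation follows from (3.2) and Cauchy–Schwarz, since $\{\chi\neq1\}$ has volume $O(\sqrt N)$. For the second, take $\zeta=1-\chi$ in (3.3), expand $\Xi=\varpi-t\Omega$, and use the first relation and (3.2).

Suppose $t=0$. The Weitzenböck formula gives $\langle|\Phi|^4\rangle\le C\langle|\Phi|^2\rangle$, with $C$ depending only on $(X,\omega,J)$. Since $|f|\le|\Phi|^2$, (3.4) bounds $a$ independently of $k$. We choose $k$ at the outset to violate this bound. For large $N$, our solutions then have $t=r/4$.

On $\hat X_{[0,N]}$ write $\Phi=\sqrt r(\alpha,\beta)$, with $\alpha\in\Omega^0(E)$ and $\beta\in\Omega^{0,2}(E)$. Here $\varpi=iF$, where $F$ is the curvature of a connection $\nabla$ on $E$. The equations become
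$$\bar\partial\alpha+\bar\partial^*\beta=0,\qquad f=\tfrac r2(1-|\alpha|^2+|\beta|^2),\qquad F^{0,2}=\tfrac r2\bar\alpha\beta.\tag{3.5}$$
Apply $\bar\partial$ to the first equation and pair with $\beta$. Since $\bar\partial^2\alpha=F^{0,2}\alpha+O(|\nabla\alpha|)$, we get
$$\big\langle|\bar\partial^*\beta|^2+\tfrac r2|\alpha|^2|\beta|^2\big\rangle\le C\langle|\nabla\alpha||\beta|\rangle.$$
The Weitzenböck formula for $\beta$ gives $2\langle|\bar\partial^*\beta|^2\rangle\ge\langle(f-C)|\beta|^2\rangle$. Substituting for $f$,
$$r\langle|\beta|^2+|\beta|^4\rangle\le C\langle|\nabla\alpha||\beta|+|\beta|^2\rangle.$$
These constants are independent of $r$. For large $r$, Cauchy–Schwarz now yields
$$\langle\mathcal Q\rangle\le Cr^{-1}\langle|\nabla\alpha|^2\rangle,\qquad \mathcal Q:=2|\bar\partial\alpha|^2+r|\alpha|^2|\beta|^2+\tfrac r4|\beta|^4.\tag{3.6}$$

Define the Yang–Mills–Higgs density and the gauge invariant Jacobian by
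$$\mathcal E=|\nabla\alpha|^2+r^{-1}|\varpi|^2+\tfrac r4(1-|\alpha|^2)^2,\qquad \mathcal J=\varpi+d\,{\rm Re}(\nabla\alpha,i\alpha).$$
Then $|\mathcal J|\le C\mathcal E$, and
$$*(\mathcal J\wedge\omega)=|\partial\alpha|^2-|\bar\partial\alpha|^2+(1-|\alpha|^2)f,\qquad |\varpi|^2=f^2+4|F^{0,2}|^2-*(\varpi\wedge\varpi).$$
With (3.5) these give the pointwise identity
$$\mathcal E=*(\mathcal J\wedge\omega)+\mathcal Q-r^{-1}*(\varpi\wedge\varpi).\tag{3.7}$$
By (3.4), $\langle\mathcal E\rangle\le2\pi a+\langle\mathcal Q\rangle$. Combining this with (3.6),
$$\langle\mathcal E+\sqrt r\,\mathcal Q\rangle\le2\pi a+Cr^{-1/2}.\tag{3.8}$$

### 3.4 Passage to the limit

We use the compactness theorem of Parise–Pigati–Stern [PPS]. On a closed oriented Riemannian four-manifold, let smooth pairs $(\alpha,\nabla)$ satisfy $|\alpha|\le1$ and have $\int\mathcal E$ bounded as $r\to\infty$. Then $\mathcal J/2\pi$ subconverges to an integral cycle of mass at most $\liminf\frac1{2\pi}\int\mathcal E$.

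*Proof of Proposition 3.1.* For each $r$ take $N$ very large. Choose a piece of length $L$ on which the integral of $\mathcal E+\sqrt r\mathcal Q$ is least, and translate it. By (3.8) we get solutions of (3.5) on $\hat X_{[0,L]}$ such that, as $r\to\infty$,
$$\int\mathcal E\le2\pi aL+o(1),\qquad\int\mathcal Q\to0.$$
Along a subsequence, $\mathcal E/2\pi$ converges to a measure $\mu$, and $\mathcal J/2\pi$ converges in the interior to a closed current $C$ dual to $k[\omega]$.

The forms $\varpi=\mathcal J-d\,{\rm Re}(\nabla\alpha,i\alpha)$ are bounded as distributions. Hence the closed forms $r^{-1/2}\varpi$, which are bounded in $L^2$, tend weakly to zero. By the div–curl lemma, $r^{-1}\varpi\wedge\varpi\to0$ as distributions. Thus (3.7) gives $\mu=C\wedge\omega$ in the interior.

Replace $\alpha$ by $\alpha/\max(1,|\alpha|)$. This does not increase $\mathcal E$. It changes $\mathcal J$ by the differential of a form bounded by $r^{-1/2}\mathcal E$, so the limit $C$ is unchanged.

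Let $B=\hat X_{[\epsilon,L-\epsilon]}$ have smooth boundary with $\mu(\partial B)=0$. Pull the pairs back to the double of $B$. Approximate them in energy by smooth pairs, and approximate the doubled metric uniformly by smooth metrics. Applying [PPS] shows that $C$ is integral in the interior of $B$, with mass at most $\mu(B)=\int_BC\wedge\omega$. So $C$ is calibrated by $\omega$. It is therefore a $J$-cycle, of area at most $aL$. $\Box$

## 4 A compact family of cylinders

In this section we prove Theorem 1.3. Let $\mathcal C$ be the space of $J$-cycles in $\hat X$ dual to $k[\omega]$. Choose $\kappa\in C_c^\infty(\mathbb R)$ with $\kappa\ge0$ and $\sum_n\kappa(\cdot-n)=1$. Define continuous functions $\mathcal A$ and $S_n$ ($n\in\mathbb Z$) on $\mathcal C$ by
$$\mathcal A(C)=\int_C\kappa(s)\,\omega,\qquad S_0=0,\qquad S_{n+1}(C)-S_n(C)=\mathcal A(\tau^{-n}C)-a.$$
Lemmas 4.1 and 4.2 hold for every $k>0$, with $a=k[\omega]^2/2$.

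### 4.1 Closing up in finite covers

A regular value $\sigma$ of $s$ is *good* for $C'\in\mathcal C$ if the support of $C'$ is smooth along $s^{-1}(\sigma)$ and transverse to it. Almost every value is good. We say that $C$ is *$\sigma$-close* to $C'$ if it is weakly close and, near this level, its support is a $C^1$-small graph over that of $C'$.

Suppose that $\tau^{-p}C$ and $\tau^{-q}C$ are both $\sigma$-close to $C'$, with $n=q-p>0$. Interpolating between the two graphs in a thin collar closes $C\cap\hat X_{[\sigma+p,\sigma+q]}$ to a cycle $\Sigma$ in $X_n$. This cycle is holomorphic for an almost complex structure close to $J$.

**Lemma 4.1.** *If the two translates are sufficiently $\sigma$-close to $C'$, then*
$$\Sigma^2\ge0,\qquad\big|\Sigma^2-2k(S_q(C)-S_p(C))\big|<\tfrac14.\tag{4.1}$$
*If $\Sigma^2=0$, the components of $\Sigma$ are disjoint embedded tori whose classes have nonzero pullback to $\hat X$. In particular, none of them lifts to $\hat X$.*

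*Proof.* The class $\Sigma-k[\omega]$ vanishes outside the collar. By Lemma 2.1(ii) it is dual to a cycle $v$ in the level, and $v^2=0$. Hence
$$\Sigma^2=2k\,\omega(\Sigma)-k^2n[\omega]^2=2k(\omega(\Sigma)-an).$$
The area of $C$ between the two levels is
$$an+S_q(C)-S_p(C)+b(\tau^{-q}C)-b(\tau^{-p}C),$$
where $b$ is the integral of $\omega$ against a fixed compactly supported function of $s$ with one jump, at $\sigma$. The function $b$ is continuous at $C'$, and the interpolation changes area very little. This proves the estimate in (4.1).

If the normalization of a component $\Sigma_i$ lifts to $\hat X$, its class pulls back to zero by Lemma 2.1(i), and $\Sigma_i^2=0$. This applies to spheres. For all other components, $\Sigma_i^2\ge0$ by adjunction. Thus $\Sigma^2\geq0$, with equality only if all products $\Sigma_i\cdot\Sigma_j$ vanish.

Assume equality. If $[\Sigma_i]$ pulled back to zero, then $\Sigma_i\cdot v=0$, so $0=\Sigma_i\cdot\Sigma=k\,\omega(\Sigma_i)$. This is impossible. In particular there are no spheres, and adjunction shows that each $\Sigma_i$ is an embedded torus. $\Box$

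### 4.2 Minimizing measures

Call $C\in\mathcal C$ *cylindrical* if it is a finite sum $\sum m_iZ_i$ of disjoint cylinders. Its *weight* is $\sum m_i^2$.

**Lemma 4.2.** *Every ergodic $\tau$-invariant probability measure on $\mathcal C$ has $\int\mathcal A\ge a$. If equality holds, almost every $C$ is cylindrical.*

*Proof.* We may assume that $\mathcal A$ is integrable. By Fubini's theorem, some $\sigma$ is good for almost every $C$. The topology of $\sigma$-closeness has a countable Borel base, so almost every $C$ is recurrent in this topology. At close returns $S_q(C)$ is bounded below, by (4.1). Birkhoff's theorem gives $\int\mathcal A\ge a$.

Suppose equality holds. Atkinson's theorem [At] says that, for an integrable function of mean zero, almost every point of a measurable set returns to it infinitely often with arbitrarily small Birkhoff sum. Apply this in both time directions. We obtain arbitrarily large $-p,q$ for which $\tau^{-p}C$ and $\tau^{-q}C$ are $\sigma$-close to $C$ and $S_q-S_p$ is small. Then the integer $\Sigma^2$ is zero.

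By Lemma 4.1, every compact part of $C$ lies in the preimage of a union of disjoint embedded tori. This preimage is a union of open annuli. So $C$ is smooth and planar, with no compact component. The pieces between the chosen levels exhaust $C$ and have boundedly many boundary circles. Hence $C$ has finite topological type.

By Poincaré recurrence, a Borel property of $\tau^{-n}C$ almost surely holds for no $n$ or for infinitely many. Consider the following properties.

* The minimum or maximum of $s$ on some component lies in $[0,1]$.
* For a given $L$, some compact connected subsurface in $\hat X_{[0,L]}$ separates a component into at least three unbounded pieces.

As $C$ has finite type, each holds for only finitely many translates, hence for none. Thus every component has exactly two ends, and $s$ is unbounded above and below on it. $\Box$

Call an invariant probability measure *minimizing* if $\int\mathcal A=a$. Its ergodic components are then minimizing too.

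Such measures exist. Take the cycle of Proposition 3.1 and translate it by $\tau^{-n}$, with $n$ uniformly distributed in $\{1,\dots,L\}$. The expected area in each compact set is bounded, so these laws are tight as $L\to\infty$. Any limit is an invariant probability measure on $\mathcal C$ with $\int\mathcal A\le a$.

Every cylinder has a definite amount of area in each period. So the almost sure weight of an ergodic minimizing measure is bounded in terms of $a$. Let $w$ be its largest possible value.

**Lemma 4.3.** *If translates of a cylindrical $C$ converge to a cylindrical $C'$, then the weight of $C'$ is at least that of $C$. If the weights are equal, the convergence is smooth, cylinder by cylinder.*

*Proof.* Write $C=\sum m_iZ_i$ and $C'=\sum m'_lZ'_l$. Along a subsequence, the translates of $Z_i$ converge to $\sum_l d_{il}Z'_l$ with integers $d_{il}\ge0$. This limit is nonzero because $Z_i$ meets every level. We have $m'_l=\sum_im_id_{il}$, so
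$$\sum_l(m'_l)^2\ge\sum_im_i^2\sum_ld_{il}^2\ge\sum_im_i^2.$$
Equality forces $(d_{il})$ to be a permutation matrix, and Allard's theorem applies. $\Box$

**Lemma 4.4.** *Let $C,C'$ be cylindrical of equal weight, and let $\sigma$ be good for $C'$. Suppose that $\tau^{-p}C$ and $\tau^{-q}C$ are sufficiently close to $C'$ and that $q-p$ is large. Then $|S_q(C)-S_p(C)|<1/(8k)$, and the core circles of $C$ are nonzero in $H_1(\hat X)$.*

*Proof.* By Lemma 4.3 the two translates are smoothly close to $C'$. For each cylinder of $C'$ choose $R$ as in Lemma 2.2. The closing operation glues the lower part of a copy of $R$ at time $q$ to the upper part of a copy at time $p$, producing another copy of $R$.

So the components of $\Sigma$ are obtained by joining essential annuli of the cylinders of $C$ end to end. They are disjoint embedded tori. Hence $\Sigma^2=0$, and (4.1) gives the estimate. If a core circle were null-homologous, the class of its torus would pull back to zero by Lemma 2.1(iii). This contradicts Lemma 4.1. $\Box$

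### 4.3 Proof of Theorem 1.3

*Step 1: a uniform area bound.* Let $C$ be typical for an ergodic minimizing measure of weight $w$. We claim that $S_n=S_n(C)$ is bounded.

By [At], $S_n$ returns near zero in both time directions. Also $S_{n+1}-S_n\ge-a$. If $S_n$ were unbounded, we could therefore find intervals $[p_\nu,q_\nu]$ with
$$q_\nu-p_\nu\to\infty,\qquad S_{q_\nu}\le S_{p_\nu},\qquad \min_{p_\nu\le n\le q_\nu}|S_n|\to\infty.$$
Indeed, follow $S_n$ forwards from a large positive value, or backwards from a large negative value, until its modulus has halved.

The empirical measures of $\tau^{-n}C$ on these intervals subconverge to a minimizing measure. Its support contains a cylindrical $C'$ of weight at most $w$. Thus $\tau^{-n_\nu}C\to C'$ for some $n_\nu\in[p_\nu,q_\nu]$. By Lemma 4.3 the weight of $C'$ is $w$. Lemma 4.4 then shows that $S_{n_\nu}$ is bounded, a contradiction.

The orbit closure of $C$ is therefore compact, and every invariant measure on it is minimizing. Choose a minimal subset and an ergodic measure on it. Replace $C$ by a typical element for this measure. It is cylindrical, and still has weight $w$ by Lemma 4.3. It is recurrent, so its cores are homologically nonzero by Lemma 4.4.

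*Step 2: smooth compactness.* Let $\tau^{-n_\nu}C\to C''$, and fix a good level $\sigma$ of $C$. By minimality there are arbitrarily large $-p,q$ for which $\tau^{-p}C''$ and $\tau^{-q}C''$ are close to $C$. The same holds with $\tau^{-n_\nu}C$ in place of $C''$ when $\nu$ is large.

By Lemma 4.3 these translates of $C$ are smoothly close to $C$ on a prescribed compact set. Hence so are their limits. Lemma 4.4 and continuity give $|S_q(C'')-S_p(C'')|\le1/(8k)$. The closing of $C''$ therefore has square zero.

By Lemma 4.1, $C''$ is smooth between the two levels, and every component of this part reaches one of them. Near these levels the supports converge with multiplicity one. So they do everywhere between the levels, and the convergence is smooth.

In each cylinder of $\tau^{-n_\nu}C$, take the annulus running from the copy of $R$ at time $p$ to the copy at time $q$. It contains the whole part of the cylinder between the two levels, and it converges to an annulus with the same property. Letting $-p,q\to\infty$ shows that the limit of each cylinder is a cylinder.

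Let $\mathcal Z$ be the closure of the set of translates of one cylinder of $C$. It is compact and invariant, and its cores are homologically nonzero.

*Step 3: disjointness.* The map $C\mapsto C+\tau^jC$ sends our measure to an ergodic minimizing measure for $2k$. By Lemma 4.2, the typical $C$ has $C+\tau^jC$ cylindrical for every $j$. So the translates of our cylinder are pairwise equal or disjoint. The same holds for their limits, by positivity of intersections. $\Box$

## 5 Closing a cylinder in $X$

A torus obtained in a finite cover need not project to an embedded one. In this section we close a cylinder in such a way that the other sheets are avoided.

### 5.1 A Liouville lemma

By compactness and Lemma 2.2, each end of a cylinder $W\in\mathcal Z$ contains infinitely many disjoint essential annuli with moduli bounded below. Hence $W$ has a conformal parametrization by $\mathbb R\times S^1$. We denote the first coordinate by $x$, increasing towards $s=+\infty$.

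This parametrization has bounded derivative. Otherwise rescaling and translating would give a nonconstant holomorphic map from $\mathbb C$ to a member of $\mathcal Z$. It would be injective by Hurwitz's theorem, which is impossible.

Consequently the normal Cauchy–Riemann operator of $W$ has the form $D=\bar\partial+B$. Here $B$ is real linear and bounded, and $\bar\partial$ comes from a unitary connection of bounded curvature. Both bounds refer to the flat metric on $\mathbb R\times S^1$.

**Lemma 5.1.** *Suppose that $D\xi=D\xi'=0$ on $W$, and that $|\xi|\ge1$, $|\xi'|\ge1$ and $\xi\neq\xi'$ everywhere. If $\xi'=\lambda\xi$ at one point, with $0<\lambda<1$, then $\xi'\equiv\lambda\xi$.*

*Proof.* The function $\ell=\log|\xi|\ge0$ satisfies $\Delta\ell=b_0+{\rm div}\,b_1$, with $b_0,b_1$ bounded. Its mean $\bar\ell(x)$ over circles is therefore $O(1+x^2)$.

On functions with zero mean over circles, the Green's kernel of $\Delta$ and its gradient are integrable. So $\ell-\bar\ell$ is the sum of a bounded function and a harmonic function $h$ with zero means. Since $\ell\ge0$, we have $\int_{S^1}|h|=O(1+x^2)$, which forces $h=0$. Thus $\log|\xi|$ has uniformly bounded oscillation on circles. The same holds for $\log|\xi'|$, and hence for $\log|\phi|$, where $\phi=\xi'/\xi$.

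The function $\phi$ omits $0$ and $1$, and $|\bar\partial\phi|\le C|{\rm Im}\,\phi|$. So the similarity principle applies to $\phi-c$ for every real $c$.

Suppose $\phi$ is not constant. Near a point where it takes a real value $c$, we have $\phi-c=c'z^n+O(|z|^{n+1})$ with $c'\neq0$. Hence $\phi^{-1}(\mathbb R)$ is a locally finite graph, $\phi$ is strictly monotone on its edges, and each vertex has both ascending and descending edges. From the given point we obtain two proper paths along which $\phi$ tends monotonically to limits $\lambda_\pm$, where
$$0\le\lambda_-<\lambda<\lambda_+\le1.$$

Each path meets all circles near one end of $W$, so $\phi$ is bounded near that end. Translates of $\phi$ towards this end subconverge. Every limit satisfies the same differential inequality and takes the value $\lambda_\pm$ on every circle. It is therefore constant, so $\phi\to\lambda_\pm$ at that end.

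It follows that the two paths go to different ends, and that $\phi-\lambda$ has winding number zero near both. But $\phi-\lambda$ has a zero, and all its zeros have positive index. This is a contradiction. $\Box$

### 5.2 Proof of Theorem 1.1

If some $W\in\mathcal Z$ is invariant under a nonzero power of $\tau$, its image in $X$ is an embedded $J$-holomorphic torus. Assume that this does not occur. Then
$$d_n=\min_{W\in\mathcal Z}{\rm dist}(W,\tau^{-n}W)\qquad(n\geq1)$$
is attained and positive, by compactness and disjointness. Infinitely many translates of one cylinder meet the compact set $Y$, so $\inf d_n=0$. We let $n\to\infty$ through values for which
$$d_n\le d_l\qquad\text{for all }0<l<n.\tag{5.1}$$
Along these values $d_n\to0$.

Choose $W=W_n$ realizing $d_n$ at a point of $\hat X_{[0,1]}$, and put $W'=\tau^{-n}W$. Along a subsequence both converge. Their limits meet, so they are the same cylinder $W_\infty$. We transfer the coordinates of $W_\infty$ to compact parts of $W$ by normal projection.

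Over larger and larger compact sets, $W'$ is the exponential graph of a normal section $\xi_n$ of $W$, with $\xi_n\to0$ smoothly. We have $|\xi_n|\ge d_n$, with equality at the chosen point. The equation for a holomorphic graph gives
$$|D\xi_n|\le C|\xi_n|(|\xi_n|+|\nabla\xi_n|).\tag{5.2}$$
By the similarity principle, $\log(|\xi_n|/d_n)\ge0$ is locally harmonic up to a uniformly bounded term. Harnack's inequality bounds it on compact sets. Hence $\xi_n/d_n$ subconverges to a solution $\xi$ of $D\xi=0$ on $W_\infty$, with $\min|\xi|=1$.

Fix a cutoff $\psi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$. Let $Q$ be the graph of $\psi(x)\xi_n$ over $0\le x\le1$. Its boundary circles are $c'\subset W'$ and $c\subset W$. Let $V\subset W$ be the annulus between $c$ and $\tau^nc'$. By Lemma 2.2 it lies in $\hat X_{[-C,n+C]}$.

The images of $Q$ and $V$ form an immersed torus $T\subset X$. Its tangent planes tend to complex lines as $n\to\infty$, so it is symplectic. We show that it is embedded for large $n$.

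The annulus $V$ injects into $X$ because the translates of $W$ are disjoint. The annulus $Q$ injects because it is close to a compact part of $W_\infty$. By construction, the interior of $Q$ misses $V$ and $\tau^{-n}V$.

Suppose that, along a subsequence, $Q$ meets $\tau^{-l}V$ for some $l\ne0,n$. Then $-C\le l\le n+C$. The cylinder $W''=\tau^{-l}W$ comes arbitrarily close to both $W$ and $W'$. Since every $d_j$ is positive, $|l|$ and $|n-l|$ tend to infinity. Thus $0<l<n$.

The cylinders $W''$ also converge to $W_\infty$, so they are graphs of sections $\xi'_n$. By (5.1),
$$|\xi_n'|\ge d_n,\qquad|\xi'_n-\xi_n|\ge(1-o(1))d_n$$
on compact sets. Where $W''$ meets $Q$, we have $\xi_n'=\lambda_n\xi_n$ with $\lambda_n\in[0,1]$.

As before, $\xi_n'/d_n$ subconverges to a solution $\xi'$, now with $|\xi'|\ge1$ and $|\xi'-\xi|\ge1$. At one point $\xi'=\lambda\xi$, and these bounds force $0<\lambda<1$. Lemma 5.1 gives $\xi'\equiv\lambda\xi$. Then $\min|\xi'|=\lambda<1$, a contradiction. Hence $T$ is embedded.

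In both cases $T\cdot T=0$ by adjunction, and $\theta|_T\neq0$ by construction. The kernel of $\theta$ in $\pi_1(T)$ is generated by the core circle of $W$. This circle has infinite order in $H_1(\hat X;\mathbb Z)$, and hence in $\pi_1(X)$. Therefore $\pi_1(T)\to\pi_1(X)$ is injective. $\Box$
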